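\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{example}[thm]{Example}
\newtheorem{defn}{Definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}{\noindent\textbf{Proof.} }
\newcommand{\qed}{\hfill$\square$\medskip}

\title{Parity of band-edge modes and the Lifshitz exponent\\ of non-monotone random media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Near a spectral edge of a random Schr\"odinger operator on $\RR^d$, the integrated density of states is expected to have a Lifshitz tail with exponent $d/2$. For the random displacement model, and for sign-indefinite alloys with competing extremal cells, only an upper bound with exponent $1/2$ was known. We prove the exponent $d/2$ for both, in every dimension $d\geq 2$. This follows from a dichotomy that applies at the bottom of the spectrum and also at the edges of gaps whose parity index vanishes. In a reflection symmetric crystal the first gap is always of this kind, once the unit cell is suitably centred. Parity reduces the edge modes to Dirichlet or Neumann modes of single cells, and the tail is then governed by the failure of these modes to match across interfaces.
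\end{abstract}

\section{Introduction}

The subject of this paper is the \emph{Lifshitz tail}. In a random medium in $\RR^d$, the number of states per unit volume within distance $\eps$ of a spectral edge is predicted to be roughly $\exp(-\eps^{-d/2})$. Such a state needs a region of diameter $\eps^{-1/2}$ in which the medium is nearly optimal, and the \emph{Lifshitz exponent} $d/2$ records the volume of that region. Estimates of this kind are a standard starting point for proofs of Anderson localization.

At the bottom of the spectrum, the prediction is a classical theorem when the potential depends monotonically on the random variables \cite{KS,PF}. At the edge of a gap, still for monotone models, Klopp \cite{K99} related it to the non-degeneracy of the band edge of the underlying crystal. Non-degeneracy is now known to be generic \cite{TY}. See also \cite{Sim,Mez,KW}.

Much less is known without monotonicity. The prototype is the \emph{random displacement model},
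\begin{equation}\label{eq:rdm}
H=-\Delta+\sum_{i\in\ZZ^d}q(x-i-a_i),
\end{equation}
in which identical atoms are shifted by independent random vectors $a_i$. Baker, Loss and Stolz \cite{BLS1,BLS2} found the configurations that minimize the energy. On the way to proving localization, Klopp, Loss, Nakamura and Stolz \cite{KLNS} showed that for $d\geq2$ the integrated density of states $\N$ obeys
\[
\limsup_{\eps\downarrow0}\frac{\log|\log \N(E_0+\eps)|}{\log\eps}\leq-\frac12
\]
at the bottom $E_0$ of the spectrum. A second standard example is an alloy whose single-site potential changes sign. Klopp and Nakamura obtained the exponent $d/2$ when one extreme coupling is energetically preferred \cite{KN1}, but only the bound $1/2$ when the two extreme couplings compete \cite{KN2}. The value $1/2$ arises from cutting a cube into one-dimensional tubes. It was not believed to be optimal (see the discussion in \cite{KLNS2}), and to our knowledge it has not been improved.

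The gap index of Section \ref{sec:per} comes from the theory of interface modes in one-dimensional crystals with inversion symmetry, as developed by Thiang and Zhang \cite{TZ} after \cite{XZC,LZ}. There, a Bloch mode at a gap edge is even or odd, so half of its Cauchy data vanishes at a symmetry point. The parity defines a bulk index, which can be changed by shifting the origin through half a period. Two media joined at an interface carry a mode exactly when their impedances match.

We regard a random medium as a crystal with an interface on every face of every cell. If a $d$-dimensional version of the index vanishes, then the edge modes are Dirichlet or Neumann modes of single cells. The energy of a state near the edge then controls the mismatch of the remaining Cauchy data on \emph{all} faces at once, and no cutting into tubes is needed. The use of reflections and Neumann cells at the bottom of the spectrum, and of unique continuation to compare neighbouring cells, is due to \cite{BLS1,BLS2,KN1,KN2}.

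\textbf{Outline and main results.} Section \ref{sec:per} deals with \emph{periodic} media. We define the index of a gap and identify the edges of gaps of index zero. We then prove that the first gap has index zero for exactly one of the $2^d$ symmetric unit cells (Theorem \ref{thm:first}). Consequently, common gaps of index zero survive arbitrary alloying (Corollary \ref{cor:SH}).

Section \ref{sec:random} deals with \emph{random} media. The main result, Theorem \ref{thm:main}, is a dichotomy: either the edge modes can be matched in every configuration and there is no Lifshitz tail, or there is a tail with exponent $d/2$. It applies at the bottom of the spectrum and at both edges of a gap of index zero. We deduce the exponent $d/2$ for the random displacement model (Theorem \ref{thm:rdm}) and for sign-indefinite alloys (Theorem \ref{thm:alloy}).

Section \ref{sec:comp} explains why one dimension is different. It also shows that our main geometric assumption cannot be dropped, and lists what remains open.

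\section{Periodic media with reflection symmetry}\label{sec:per}

\subsection{Preliminaries}

Let $Y=(-\frac12,\frac12)^d$ be the unit cell, and let $R_j$ be the reflection $x_j\mapsto-x_j$. A \textbf{cell potential} is a real function $v\in L^\infty(Y)$. It is \textbf{symmetric} if $v\circ R_j=v$ for all $j$. We write $\lambda_m^D(v)$ and $\lambda_m^N(v)$, $m\geq1$, for the Dirichlet and Neumann eigenvalues of $-\Delta+v$ on $Y$, counted with multiplicity, and we put $\lambda_0^D=-\infty$.

A bounded family $(v_i)_{i\in\ZZ^d}$ of cell potentials defines
\[
H=-\Delta+V,\qquad V(x+i)=v_i(x)\quad(x\in Y).
\]
A \textbf{cube} $\Lambda$ of side $L$ is a cubical block of $L^d$ cells, and we use the same letter for its set of indices. The Dirichlet and Neumann restrictions of $H$ to $\Lambda$ are $H_\Lambda^D$ and $H_\Lambda^N$. They have $n_\Lambda^D(E)$ and $n_\Lambda^N(E)$ eigenvalues in $(-\infty,E]$. Apart from Bloch functions, all functions are real, and $\|\cdot\|$ is the $L^2$ norm.

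We use two standard facts.
\begin{itemize}
\item A cell eigenfunction extends across the faces, by even (Neumann) or odd (Dirichlet) reflection, to a solution of an equation with bounded potential. It therefore belongs to $H^2(Y)\cap C^1(\overline Y)$.
\item A solution of $\Delta u=Wu$ with $W$ bounded, on a connected open set, vanishes identically if it vanishes on an open subset \cite[Section XIII.13]{RS}. The same holds if $u$ and its normal derivative vanish on a flat piece of the boundary, since $u$ can be extended by zero across that piece.
\end{itemize}

The first lemma is the usual bracketing argument for gaps; compare \cite{LP}.

\begin{lem}\label{lem:bracket}
Let $n\geq0$, and suppose that $\lambda_n^D(v_i)\leq E_-<E_+\leq\lambda^N_{n+1}(v_i)$ for all $i$. Then, for every cube of side $L$, both $H_\Lambda^D$ and $H_\Lambda^N$ have exactly $nL^d$ eigenvalues in $(-\infty,E_-]$ and none in $(E_-,E_+)$. Moreover, $H$ has no spectrum in $(E_-,E_+)$.
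\end{lem}

\pf Both operators lie between the direct sum of the Neumann cell operators and that of the Dirichlet cell operators. The first sum has at most $nL^d$ eigenvalues below $E_+$. The second has at least $nL^d$ eigenvalues in $(-\infty,E_-]$. The first claim follows by min--max. The second follows because $H_\Lambda^D\to H$ in the strong resolvent sense as $\Lambda$ exhausts $\RR^d$. \qed

For $i\in\ZZ^d$, put $R^i=R_1^{i_1}\cdots R_d^{i_d}$ and $|i|=i_1+\dots+i_d$. Let $\phi$ be a cell eigenfunction for $v$. Set $s=+1$ if it is a Neumann eigenfunction and $s=-1$ if it is a Dirichlet one. Repeated reflection gives
\begin{equation}\label{eq:reflect}
\Phi(x+i)=s^{|i|}\phi(R^ix),\qquad x\in Y,
\end{equation}
which solves the eigenvalue equation on $\RR^d$ for the configuration $v_i=v\circ R^i$.

Now let $v$ be symmetric. The \textbf{crystal} of $v$ is the periodic operator with $v_i=v$ for all $i$. Its Bloch eigenvalues $E_1(k)\leq E_2(k)\leq\cdots$ satisfy
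\begin{equation}\label{eq:bloch}
\lambda_m^N(v)\leq E_m(k)\leq\lambda_m^D(v).
\end{equation}

\begin{lem}\label{lem:parity}
If $v$ is symmetric, every Dirichlet or Neumann eigenvalue of the cell is a Bloch eigenvalue at some $k\in\{0,\pi\}^d$.
\end{lem}

\pf The reflections commute with each other and with the cell operator. So we may choose the eigenfunction to be even or odd in each variable. Then \eqref{eq:reflect} satisfies $\Phi(x+e_j)=\pm\Phi(x)$ for each $j$. \qed

\subsection{A bulk index}

Suppose that the crystal has a gap $G=(\max E_n,\min E_{n+1})$ above its $n$-th band.

\begin{defn}
The \textbf{index} of $G$, with respect to the cell $Y$, is
\[
\gamma(G)=n_Y^N(E)-n_Y^D(E),\qquad E\in G.
\]
\end{defn}

By Lemma \ref{lem:parity}, this does not depend on $E\in G$.

\begin{prop}\label{prop:index}
We have $\gamma(G)=0$ if and only if $\lambda_n^D(v)<\lambda_{n+1}^N(v)$. In that case
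\[
G=\big(\lambda_n^D(v),\lambda_{n+1}^N(v)\big),
\]
and both edges of $G$ are attained at points of $\{0,\pi\}^d$.
\end{prop}

\pf By \eqref{eq:bloch}, the interval $(\lambda_n^D,\lambda_{n+1}^N)$ is contained in $G$, and $n_Y^D(E)\leq n\leq n_Y^N(E)$ on $G$. If the interval is non-empty, both counts equal $n$ on it, so $\gamma(G)=0$. If $\gamma(G)=0$, both counts equal $n$ throughout $G$, so $G$ coincides with the interval. The last claim follows from Lemma \ref{lem:parity}. \qed

\begin{rem}
Index zero means that the lower edge has a Bloch mode that is odd about the faces of the cell, and the upper edge has one that is even about them. For $d=1$, this is one of the two values of the parity index of \cite{TZ}, taken at the cell boundary.
\end{rem}

\subsection{The first gap}

A periodic potential that is even about $x_j=0$ is also even about $x_j=\frac12$. So there are $2^d$ symmetric unit cells $Y+\theta$, $\theta\in\{0,\frac12\}^d$, and the index depends on which one is used.

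\begin{thm}\label{thm:first}
Let $v$ be symmetric, and suppose that its crystal has a gap $G$ above the first band. Then $G$ has index zero for exactly one of the cells $Y+\theta$. For that cell, $G=(\lambda_1^D,\lambda_2^N)$.
\end{thm}

\pf Fix $E\in G$. A word $\tau\in\{NN,ND,DN,DD\}^d$ prescribes boundary conditions on $(0,\frac12)^d$: the first letter of the $j$-th slot refers to $x_j=0$, and the second to $x_j=\frac12$. Let $\nu(\tau)$ be the number of eigenvalues below $E$ with these conditions. Replacing an $N$ by a $D$ cannot increase $\nu$.

At $k\in\{0,\pi\}^d$, the Bloch problem splits by parity into $2^d$ such problems. The $j$-th slot is $NN$ or $DD$ if $k_j=0$, and it is $ND$ or $DN$ if $k_j=\pi$. For each such $k$, the $2^d$ values of $\nu$ add up to $1$.

Step 1. At $k=0$ the largest value belongs to $(NN,\dots,NN)$. Hence $\nu(NN,\dots,NN)=1$.

Step 2. Take $k=\pi e_j$, and consider the two words with $NN$ in every slot except the $j$-th. Every other word at this $k$ arises from one of them by replacing some letters $N$ by $D$. So one of the two has $\nu=1$, and the other has $\nu=0$.

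The substitution $x_j\mapsto\frac12-x_j$ exchanges the two letters of the $j$-th slot, and amounts to shifting the cell by half a period. After making this substitution where necessary, we may assume for every $j$ that the word with $DN$ in slot $j$ and $NN$ elsewhere has $\nu=0$. By monotonicity,
\begin{equation}\label{eq:firstD}
\nu(\tau)=0\quad\text{whenever some slot of $\tau$ begins with $D$.}
\end{equation}

Step 3. At $k=(\pi,\dots,\pi)$, the only word not covered by \eqref{eq:firstD} is $(ND,\dots,ND)$. So this word has $\nu=1$.

Step 4. The Neumann problem on $Y$ splits into the words in $\{NN,DN\}^d$, and the Dirichlet problem into those in $\{ND,DD\}^d$. By Steps 1--3, each problem has exactly one eigenvalue below $E$. Thus $\gamma(G)=0$.

For a cell with $\theta_j=\frac12$, all words of the Dirichlet problem begin with $D$ in slot $j$. So there is no Dirichlet eigenvalue below $E$, while \eqref{eq:bloch} gives at least one Neumann eigenvalue. The index for that cell is therefore positive. The formula for $G$ is Proposition \ref{prop:index}. \qed

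Combining Proposition \ref{prop:index} with Lemma \ref{lem:bracket} gives a version, in any dimension, of the statement that Saxon and Hutner \cite{SH} proposed for one-dimensional alloys.

\begin{cor}\label{cor:SH}
Take finitely many symmetric cell potentials whose crystals have gaps of index zero above the $n$-th band. Then the intersection of these gaps is free of spectrum for every arrangement of the cells on $\ZZ^d$.
\end{cor}

\begin{rem}
In general, band edges need not occur at symmetry points \cite{HKSW}. Theorem \ref{thm:first} and Proposition \ref{prop:index} show that both edges of the first gap do, for reflection symmetric crystals. The lowest band function of such crystals was studied earlier, by other methods, in \cite{HHO}.
\end{rem}

\section{Random media}\label{sec:random}

\subsection{Basic setup and notation}

Let $\mathsf P$ be a probability measure on the cell potentials, with compact support $\A\subset L^\infty(Y)$. Let the $v_i$ be independent with law $\mathsf P$. The cells need not be symmetric. The integrated density of states is
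\[
\N(E)=\lim_{L\to\infty}L^{-d}\,\mathbb E\,n_\Lambda^D(E).
\]
The limit exists by superadditivity, and agrees with the other usual definitions at points of continuity \cite{PF}. For every cube of side $L$, bracketing gives
\begin{equation}\label{eq:ids}
L^{-d}\,\mathbb E\,n_\Lambda^D(E)\leq\N(E)\leq L^{-d}\,\mathbb E\,n_\Lambda^N(E).
\end{equation}

Fix $n\geq0$, and assume throughout that
\begin{equation}\label{eq:gap}
E_-:=\max_{v\in\A}\lambda_n^D(v)\;<\;E_+:=\min_{v\in\A}\lambda_{n+1}^N(v).
\end{equation}
For $n=0$ this is automatic, and $E_+$ will be the bottom of the spectrum. For $n\geq1$ and symmetric cells, it says that the pure crystals have gaps of index zero above the $n$-th band, with a point in common. By Lemma \ref{lem:bracket}, $\N=n$ on $(E_-,E_+)$.

We treat the two edges together. Fix a sign $s$, with $s=+$ if $n=0$, and put $E_*=E_s$. The quantity to be estimated is
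\[
\N_*(\eps)=s\big(\N(E_*+s\eps)-n\big)\geq0 .
\]
Let $h_v$ be the operator $-\Delta+v$ on $Y$, with Neumann conditions if $s=+$ and Dirichlet conditions if $s=-$. Define
\[
w(v)=\begin{cases}\lambda_{n+1}^N(v)-E_+,&s=+,\\ E_--\lambda_n^D(v),&s=-.\end{cases}
\]
This is continuous and non-negative on $\A$. The \textbf{extremal cells} form the set $\A_*=\{v\in\A:w(v)=0\}$. The \textbf{edge modes} of $v\in\A_*$ form the space $\E(v)=\ker(h_v-E_*)$. We make two assumptions.

\begin{itemize}
\item[(A1)] The set $\A_*$ is finite and invariant under $v\mapsto v\circ R_j$ for each $j$. There is $c>0$ with $w(v)\geq c\,\mathrm{dist}_{L^\infty}(v,\A_*)^2$ on $\A$.
\item[(A2)] At least one of the following holds.
\begin{itemize}
\item[(a)] Every $v\in\A_*$ is symmetric and has $\dim\E(v)=1$.
\item[(b)] All $v\in\A_*$ coincide on a connected open set $O\subset Y$. This set is invariant under the $R_j$, and for each face of $Y$ it contains a half-ball whose flat side lies on that face.
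\end{itemize}
\end{itemize}

The inequality in (A1) is automatic if $\A$ is finite. For $d\geq2$, condition (b) holds whenever the cells agree near $\partial Y$, since $O$ can then be a collar of the boundary.

For each $v\in\A$ we fix a nearest point $v^*\in\A_*$. Positive constants $c,C$ depend only on $d,\mathsf P,n,s$, and may change from line to line.

\subsection{Edge modes and matching at an interface}

One of the two Cauchy data of an edge mode vanishes on $\partial Y$. We denote the other, on the faces $x_j=\pm\frac12$, by
\[
T_j^\pm\phi=\begin{cases}\phi|_{x_j=\pm1/2},&s=+,\\ \partial_j\phi|_{x_j=\pm1/2},&s=-.\end{cases}
\]
Both are functions of the remaining $d-1$ variables, and $T_j^-\phi=T_j^+(s\,\phi\circ R_j)$.

Given a configuration on a cube $\Lambda$, a \textbf{field} is a family $\phi=(\phi_i)_{i\in\Lambda}$ with $\phi_i\in\E(v_i^*)$. We put $\|\phi\|^2=\sum_i\|\phi_i\|^2$. Its \textbf{mismatch} on the interior face $F$ between the cells $i$ and $i+e_j$ is
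\[
m_F=T_j^+\phi_i-T_j^-\phi_{i+e_j},
\]
and its \textbf{interface energy} is
\[
\D(\phi)=\sum_F\|m_F\|^2+\sum_{i\in\Lambda}w(v_i)\|\phi_i\|^2 .
\]
The field is \textbf{matched} if every $m_F$ vanishes. In that case the $\phi_i$ fit together into a solution on $\Lambda$, at energy $E_*$, for the configuration $(v_i^*)$. This is the counterpart of impedance matching in \cite{TZ}. By \eqref{eq:reflect}, the configuration $v\circ R^i$ with $v\in\A_*$ carries a non-zero matched field.

\begin{defn}
The edge $E_*$ is \textbf{frustrated} if $\A\neq\A_*$, or if some configuration of extremal cells on some cube has no non-zero matched field.
\end{defn}

The next lemma is the only place in the general argument where (A2) is used. It says that the amplitude of a field cannot drift without paying for it in mismatch.

\begin{lem}\label{lem:drift}
For $x,y\in\Lambda$, let $\ell_j(x,y)$ be the set of interior faces crossed by the line in direction $j$ through the cell $(y_1,\dots,y_{j-1},x_j,\dots,x_d)$. Then every field satisfies
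\begin{equation}\label{eq:path}
\|\phi_x\|\leq C\Big(\|\phi_y\|+\sum_{j=1}^d\sum_{F\in\ell_j(x,y)}\|m_F\|\Big),
\end{equation}
with $C$ independent of the cube.
\end{lem}

\pf Step 1. We construct norms $g_1,\dots,g_d$ on each of the spaces $\E(v)$ such that
\begin{equation}\label{eq:kato}
|g_j(\phi)-g_j(\phi')|\leq C\,\|T_j^+\phi-T_j^-\phi'\|
\end{equation}
for all $v,v'\in\A_*$, $\phi\in\E(v)$ and $\phi'\in\E(v')$.

In case (a), an edge mode is even or odd in $x_j$. So we may put $g_j(\phi)=\|T_j^+\phi\|=\|T_j^-\phi\|$. This is a norm by uniqueness for the Cauchy problem, and \eqref{eq:kato} is the triangle inequality.

In case (b), put $g_j(\phi)=\|\phi\|_{L^2(O)}$. This is a norm by unique continuation. Since $v$ and $v'\circ R_j$ agree on $O$, the function
\[
\psi=\phi-s\,\phi'\circ R_j
\]
solves $(-\Delta+v-E_*)\psi=0$ there. Its Cauchy data on $x_j=\frac12$ are $0$ and $T_j^+\phi-T_j^-\phi'$. If the latter vanishes, then $\psi=0$ on $O$. Both $\psi|_O$ and $T_j^+\phi-T_j^-\phi'$ are linear in $(\phi,\phi')$, which ranges over finitely many finite-dimensional spaces. Therefore
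\[
\|\psi\|_{L^2(O)}\leq C\,\|T_j^+\phi-T_j^-\phi'\|.
\]
As $O$ is invariant under $R_j$, this gives \eqref{eq:kato}.

Step 2. Sum \eqref{eq:kato} along a line in direction $j$, and use that $g_j$ is equivalent to $\|\cdot\|$. For any two cells $i,i'$ on that line, we get
\[
\|\phi_i\|\leq C\Big(\|\phi_{i'}\|+\sum_F\|m_F\|\Big),
\]
where $F$ runs over the faces crossed by the line. Apply this $d$ times, changing the coordinates of $x$ into those of $y$ one at a time. \qed

\subsection{Eigenvalues near the edge and nearly matched fields}

We first show that a matched field produces an eigenvalue close to the edge.

\begin{lem}\label{lem:trial}
Let $L$ be large. Suppose that a configuration $(u_i)$ of extremal cells on a cube $\Lambda$ of side $L$ has a non-zero matched field, and that $\|v_i-u_i\|_\infty\leq L^{-2}$ for all $i\in\Lambda$. Then each of $H_\Lambda^D$ and $H_\Lambda^N$ has an eigenvalue $\lambda$ with
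\[
0\leq s(\lambda-E_*)\leq CL^{-2}.
\]
\end{lem}

\pf Let $\Phi$ be the solution obtained by gluing the field. By \eqref{eq:path}, its norms on the individual cells are comparable to one another. Also $\|\nabla\Phi\|\leq C\|\Phi\|$, since the spaces $\E(v)$ are finite-dimensional.

Choose $\chi\in C_c^\infty(\Lambda)$ equal to $1$ on the concentric cube of half the side, with $|\nabla\chi|\leq C/L$ and $|\Delta\chi|\leq C/L^2$. Then $f=\chi\Phi$ satisfies $\|f\|\geq c\|\Phi\|$. Let $X=s(H_\Lambda-E_*)$, with either boundary condition. We have
\[
\|Xf\|\leq CL^{-1}\|f\|,\qquad |\langle f,Xf\rangle|\leq\int|\nabla\chi|^2\Phi^2+L^{-2}\|f\|^2\leq CL^{-2}\|f\|^2 .
\]
Put $2b=\min(1,E_+-E_-)$. Then
\[
\|Xf\|^2+b\langle f,Xf\rangle\leq CL^{-2}\|f\|^2,
\]
so some eigenvalue $\xi$ of $X$ satisfies $\xi(\xi+b)\leq CL^{-2}$. By Lemma \ref{lem:bracket}, either $\xi\geq0$ or $\xi\leq-2b$. The second case would give $\xi(\xi+b)\geq2b^2$, which is impossible for large $L$. Hence $0\leq\xi\leq CL^{-2}/b$. \qed

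For the converse we need an estimate on a single cell. Put
\[
\q_v[u]=\int_Y|\nabla u|^2+(v-E_*)u^2 .
\]
If $s=+$, let $\W(v)$ consist of the functions in $H^1(Y)$ that are orthogonal to the first $n$ eigenfunctions of $h_v$. If $s=-$, let $\W(v)$ be the span of those $n$ eigenfunctions. Let $\Pi_v$ be the orthogonal projection of $L^2(Y)$ onto $\E(v^*)$.

\begin{lem}\label{lem:cell}
For all $v\in\A$ and $u\in\W(v)$,
\[
\|u-\Pi_vu\|_{H^1}^2+w(v)\|u\|^2\leq C\,s\,\q_v[u].
\]
\end{lem}

\pf Put $X=s(h_v-E_*)$ and $X^*=s(h_{v^*}-E_*)$; here the star does not denote an adjoint. On $\W(v)$ we have $X\geq w(v)\geq0$. This bounds the second term.

Write $u=u'+u''$, where $u'$ is the spectral component of $u$ for $X$ in $[0,1]$. Then
\[
\|Xu'\|^2\leq s\q_v[u],\qquad \|u''\|^2\leq s\q_v[u'']\leq s\q_v[u].
\]
Since $\|\nabla u''\|^2\leq|\q_v[u'']|+C\|u''\|^2$ and $\Pi_v$ is bounded on $H^1$, we obtain
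\[
\|(1-\Pi_v)u''\|_{H^1}^2\leq Cs\q_v[u].
\]
The operator $X^*$ has compact resolvent and kernel $\E(v^*)$, and there are only finitely many possible $v^*$. Hence
\[
\|(1-\Pi_v)u'\|_{H^1}\leq C\|X^*u'\|\leq C\|Xu'\|+C\|v-v^*\|_\infty\|u\|.
\]
By (A1), $\|v-v^*\|_\infty^2\leq Cw(v)$. So the square of the right side is at most $Cs\q_v[u]$. \qed

Let $\mathcal B(\Lambda,\eps)$ denote the event
\[
n_\Lambda^N(E_++\eps)>nL^d\quad\text{if }s=+,\qquad\qquad n_\Lambda^D(E_--\eps)<nL^d\quad\text{if }s=-.
\]

\begin{prop}\label{prop:reduce}
There is $\eps_0>0$, independent of $\Lambda$, with the following property. If $\eps\leq\eps_0$ and $\mathcal B(\Lambda,\eps)$ occurs, then some non-zero field satisfies
\[
\D(\phi)\leq C\eps\|\phi\|^2 .
\]
\end{prop}

\pf We will find a non-zero family $u=(u_i)$, with $u_i\in\W(v_i)$, such that the field $\phi_i=\Pi_{v_i}u_i$ obeys
\begin{equation}\label{eq:goal}
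A^2+\mu^2\leq C\eps\|u\|^2,\qquad\text{where}\quad A^2=\sum_is\q_{v_i}[u_i],\quad\mu^2=\sum_F\|m_F\|^2 .
\end{equation}
This suffices. Indeed, Lemma \ref{lem:cell} then gives $\D(\phi)+\|u-\phi\|^2\leq C\eps\|u\|^2$. For small $\eps$ it follows that $\|\phi\|^2=\|u\|^2-\|u-\phi\|^2\geq\frac12\|u\|^2$.

Step 1: the even edge, $s=+$. The eigenfunctions of $H_\Lambda^N$ with eigenvalue at most $E_++\eps$ span a space of dimension greater than $nL^d$. So this space contains some $u\neq0$ whose restriction $u_i$ to each cell lies in $\W(v_i)$. For this function, $A^2\leq\eps\|u\|^2$.

Since $u\in H^1(\Lambda)$, its restrictions to two adjacent cells $i,i'$ have the same trace on their common face $F$. The trace theorem gives
\[
\|m_F\|\leq C\big(\|u_i-\phi_i\|_{H^1}+\|u_{i'}-\phi_{i'}\|_{H^1}\big).
\]
Thus $\mu^2\leq CA^2$ by Lemma \ref{lem:cell}, and \eqref{eq:goal} holds.

Step 2: a correction for the odd edge, $s=-$. Now $\W=\bigoplus_i\W(v_i)$ is a subspace of $H_0^1(\Lambda)$ of dimension $nL^d$. The mismatches are jumps of the normal derivative, and we use them to lower the energy.

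All mismatches in direction $j$ lie in one fixed finite-dimensional space of functions on the face. Choose an orthonormal basis $y_\alpha$ of this space. By density, there are smooth functions $z_\alpha$, compactly supported in the open face, with $\langle y_\beta,z_\alpha\rangle=\delta_{\alpha\beta}$. Multiply them by a bump function of $x_j$ that equals $1$ on the face. This defines a linear map $m\mapsto J_Fm$ into smooth functions supported in the interior of the two cells adjacent to $F$, with
\[
\int_Fm\,J_Fm=\|m\|^2,\qquad\|J_Fm\|_{H^1}\leq C\|m\|.
\]
The function $J_Fm$ vanishes on all other faces. For $u\in\W$, put $\eta=\sum_FJ_Fm_F$. Then $\eta$ depends linearly on $u$, and
\[
\|\eta\|_{H^1}\leq C\mu\leq C\|u\|.
\]

Step 3: the gain in energy. Let $\q$ be the form of $H_\Lambda^D-E_-$, so that $\q[u]=-A^2$. The field $\phi$ may be regarded as an element of $H_0^1(\Lambda)$. Green's formula on each cell gives
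\[
\q(\phi,\eta)=\mu^2+\sum_i\int_{Y+i}(v_i-v_i^*)\,\phi_i\,\eta .
\]
By (A1) and Lemma \ref{lem:cell}, both the last sum and $\q(u-\phi,\eta)$ are bounded in absolute value by $CA\mu$. For $t>0$ we obtain
\[
\q[u-t\eta]\leq-A^2-2t\mu^2+CtA\mu+Ct^2\mu^2 .
\]
Fix a small $t$, depending only on the constants. Then $f(u)=u-t\eta$ satisfies
\begin{equation}\label{eq:gain}
\q[f(u)]\leq-c(A^2+\mu^2),\qquad\|f(u)\|\leq C\|u\|.
\end{equation}

Suppose that $\q[f(u)]<-\eps\|f(u)\|^2$ for every non-zero $u\in\W$. Then the linear map $f$ is injective, and min--max gives $n_\Lambda^D(E_--\eps)\geq nL^d$. This contradicts $\mathcal B(\Lambda,\eps)$. So some $u\neq0$ has $\q[f(u)]\geq-\eps\|f(u)\|^2$, and \eqref{eq:gain} yields \eqref{eq:goal}. \qed

\subsection{Lifshitz tails induced by frustration}

At a frustrated edge, a positive fraction of a typical cube penalizes every field. Lemma \ref{lem:drift} spreads this penalty over the whole cube. We do this by averaging over paths, as in \cite{DS}.

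\begin{lem}\label{lem:poincare}
Suppose that $E_*$ is frustrated. There is an integer $\ell$ such that, if $L$ is a multiple of $\ell$, then with probability at least $1-e^{-cL^d}$ every field on $\Lambda$ satisfies
\[
\|\phi\|^2\leq CL^2\,\D(\phi).
\]
\end{lem}

\pf Step 1. We define good blocks. If $\A\neq\A_*$, choose $w_0>0$ with $\mathsf P(w\geq w_0)>0$. Take $\ell=1$, and call a cell good if $w\geq w_0$ on it.

Otherwise $\A=\A_*$ is finite, and some configuration on a cube of side $\ell$ has no non-zero matched field. Call a block of side $\ell$ good if it carries this configuration. The sum of $\|m_F\|^2$ over the interior faces of a good block is then a positive definite form on a finite-dimensional space.

In both cases a block is good with some probability $p_0>0$. Partition $\Lambda$ into blocks, and let $S$ be the set of cells in good blocks. Then
\begin{equation}\label{eq:good}
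\sum_{y\in S}\|\phi_y\|^2\leq C\,\D(\phi).
\end{equation}
The blocks are independent. By Hoeffding's inequality, $|S|\geq\frac12p_0L^d$ with probability at least $1-e^{-cL^d}$.

Step 2. The double sum in \eqref{eq:path} has at most $dL$ terms. Hence
\[
\|\phi_x\|^2\leq C\|\phi_y\|^2+CL\sum_j\sum_{F\in\ell_j(x,y)}\|m_F\|^2 .
\]
The condition $F\in\ell_j(x,y)$ fixes $d-1$ of the $2d$ coordinates of $(x,y)$. So it holds for at most $L^{d+1}$ pairs. Summing over $x\in\Lambda$ and $y\in S$ gives
\[
|S|\,\|\phi\|^2\leq CL^d\sum_{y\in S}\|\phi_y\|^2+CL^{d+2}\sum_F\|m_F\|^2 .
\]
Now use \eqref{eq:good} and the lower bound on $|S|$. \qed

The lower bound on the tail involves the weight that $\mathsf P$ puts near the extremal cells,
\[
p(\delta)=\min_{u\in\A_*}\mathsf P\big(\|v-u\|_\infty\leq\delta\big)>0 .
\]

\begin{thm}\label{thm:main}
Assume \eqref{eq:gap}, (A1) and (A2). The following hold for all sufficiently small $\eps>0$.
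\begin{enumerate}
\item[(i)] If $E_*$ is frustrated, then
\[
c\,\eps^{d/2}\,p(c\eps)^{C\eps^{-d/2}}\;\leq\;\N_*(\eps)\;\leq\;\exp\big(-c\,\eps^{-d/2}\big).
\]
In particular, if $p(\delta)\geq\delta^\kappa$ for some $\kappa$ and all small $\delta$, then
\begin{equation}\label{eq:exponent}
\lim_{\eps\downarrow0}\frac{\log|\log\N_*(\eps)|}{\log\eps}=-\frac d2 .
\end{equation}
If every extremal cell is an atom of $\mathsf P$, then
\begin{equation}\label{eq:sharp}
c\,\eps^{-d/2}\leq-\log\N_*(\eps)\leq C\,\eps^{-d/2}.
\end{equation}
\item[(ii)] If $E_*$ is not frustrated, then $\N_*(\eps)\geq c\,\eps^{d/2}$, so there is no Lifshitz tail.
\end{enumerate}
\end{thm}

\pf Step 1: the upper bound. For $\eps\leq1$, Neumann bracketing gives $n_\Lambda^N(E_++\eps)\leq CL^d$. Apply the right inequality of \eqref{eq:ids} if $s=+$, and the left one if $s=-$. In either case,
\[
\N_*(\eps)\leq C\,\mathbb P\big(\mathcal B(\Lambda,\eps)\big).
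\]
Let $L$ be the largest multiple of $\ell$ with $L\leq c_1\eps^{-1/2}$. If $c_1$ is small enough, the conclusions of Proposition \ref{prop:reduce} and Lemma \ref{lem:poincare} are incompatible. Hence $\mathbb P(\mathcal B(\Lambda,\eps))\leq e^{-cL^d}$, which proves the upper bound in (i).

Step 2: the lower bounds. Choose $L$ of order $\eps^{-1/2}$, so large that the bound $CL^{-2}$ in Lemma \ref{lem:trial} is less than $\eps$. Let $P_L$ be the probability that the hypothesis of that lemma holds. On this event, Lemmas \ref{lem:bracket} and \ref{lem:trial} give
\[
n_\Lambda^D(E_++\eps)\geq nL^d+1\quad\text{if }s=+,\qquad\qquad n_\Lambda^N(E_--\eps)\leq nL^d-1\quad\text{if }s=-.
\]
Off the event, the same inequalities hold without the terms $\pm1$. By \eqref{eq:ids},
\[
\N_*(\eps)\geq L^{-d}P_L .
\]
For $u\in\A_*$, the configuration $u\circ R^i$ is extremal by (A1), and it has a non-zero matched field. So $P_L\geq p(L^{-2})^{L^d}$, which gives the lower bound in (i). If $E_*$ is not frustrated, then $P_L=1$, which gives (ii). Finally, \eqref{eq:exponent} and \eqref{eq:sharp} follow by taking logarithms. \qed

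\begin{rem}
The lower bounds show that $E_*$ belongs to the almost sure spectrum, so it is a true spectral edge. Case (ii) does occur; see the examples in \cite{KN1,KN2}.
\end{rem}

\subsection{The random displacement model}

Let $d\geq2$. We take the setting of \cite{KLNS}. The function $q$ is smooth, real, even in each variable, and supported in $[-r,r]^d$ with $r<\frac14$. The displacements $a_i$ in \eqref{eq:rdm} are independent and identically distributed in
\[
\Gamma=[-\tfrac12+r,\tfrac12-r]^d,
\]
and the support of their law contains all $2^d$ corners of $\Gamma$. Put $e(a)=\lambda_1^N(q(\cdot-a))$. We quote the following result from \cite{BLS1} and \cite[Section 2]{KLNS}.

\begin{quote}
If $e$ does not vanish identically on $\Gamma$, then it attains its minimum $E_0$ exactly at the corners, and
\begin{equation}\label{eq:corner}
e(a)-E_0\geq c\,\mathrm{dist}(a,\text{corners}),\qquad a\in\Gamma.
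\end{equation}
\end{quote}

\begin{thm}\label{thm:rdm}
Consider the model \eqref{eq:rdm} under these assumptions.
\begin{enumerate}
\item[(i)] Suppose that $e\not\equiv0$. Then, for small $\eps$,
\[
\N(E_0+\eps)\leq\exp\big(-c\,\eps^{-d/2}\big).
\]
If the $\delta$-neighbourhood of each corner has probability at least $\delta^\kappa$, for some $\kappa$ and all small $\delta$, then the Lifshitz exponent is exactly $d/2$ in the sense of \eqref{eq:exponent}. If each corner is an atom, then \eqref{eq:sharp} holds.
\item[(ii)] Suppose that the law is carried by the corners, and that \eqref{eq:gap} holds for some $n\geq1$. Then \eqref{eq:sharp} holds at each edge $E_*\in\{E_-,E_+\}$ with $E_*\notin\pi^2\ZZ$.
\end{enumerate}
\end{thm}

\pf Step 1: the assumptions. In both parts, the extremal cells are those whose displacement is a corner. The map $a\mapsto q(\cdot-a)$ is Lipschitz into $L^\infty$. So (A1) follows from \eqref{eq:corner} in part (i), and it is trivial in part (ii). The Lipschitz bound also turns the hypothesis on neighbourhoods of the corners into the hypothesis on $p(\delta)$ in Theorem \ref{thm:main}.

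For a corner $a$, put $K_a=a+[-r,r]^d$. These cubes are pairwise disjoint. Their complement in $Y$ is
\[
O=\bigcup_{j=1}^d\big\{x\in Y:|x_j|<\tfrac12-2r\big\}.
\]
This set is connected and invariant under the reflections. Since $d\geq2$, it contains a half-ball at the centre of each face. All extremal cell potentials vanish on $O$, so (A2)(b) holds.

It remains to prove frustration. We may assume that $\A=\A_*$. The argument follows the idea of \cite{BLS2}.

Step 2: a matched field yields a free eigenfunction. Give every cell of a cube of side $2$ the same corner displacement $a$, and suppose that there is a non-zero matched field. By \eqref{eq:path}, none of its components vanishes.

Let $\phi,\phi'$ be the components on two cells that are adjacent in direction $1$. Then $\psi=s\,\phi'\circ R_1$ is an edge mode for the corner $a'=R_1a\neq a$. As in the proof of Lemma \ref{lem:drift}, $\phi=\psi$ on $O$. By unique continuation, the equality extends to the connected set $Y\setminus(K_a\cup K_{a'})$. We may therefore define
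\[
u=\phi\ \text{ on }Y\setminus K_a,\qquad u=\psi\ \text{ on }Y\setminus K_{a'}.
\]
This is a non-zero solution of $-\Delta u=E_*u$ on $Y$, with Neumann conditions if $s=+$ and Dirichlet conditions if $s=-$. Hence $E_*\in\pi^2\ZZ$. This proves frustration in part (ii).

Step 3: the bottom of the spectrum. In part (i), $\phi$ and $\psi$ are ground states, so $u$ does not change sign. Thus $u$ is constant and $E_0=0$. We may assume that $\phi=1$ outside $K_a$.

The normal derivative of $\phi$ then vanishes on every face of $K_a$. So $\phi|_{K_a}$ is the Neumann ground state of the cube $K_a$, and it is even about the centre of that cube in each variable. In each direction, one of the two faces of $K_a$ passes through the interior of $Y$, and $\phi=1$ on it. By symmetry, $\phi=1$ on all of $\partial K_a$.

Extend $\phi|_{K_a}$ by $1$ to $\RR^d$. The result is a positive solution of $(-\Delta+q(\cdot-a))\phi=0$. For any $b\in\Gamma$, its translate by $b-a$ satisfies Neumann conditions on $\partial Y$. Hence $e(b)=0$ for all $b$, contrary to assumption.

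So the edge is frustrated in both parts, and Theorem \ref{thm:main}(i) applies. \qed

\subsection{Alloys with a sign-changing single-site potential}

Let $v_0$ and $u$ be symmetric cell potentials, with $u$ not almost everywhere constant. No sign condition is imposed on $u$. Consider
\[
v_i=v_0+t_iu,
\]
where the $t_i$ are independent and identically distributed, with compact support $T\subset\RR$.

\begin{thm}\label{thm:alloy}
Let $d\geq1$, and let $T$ have at least three points. Let $E_*$ be either the bottom of the spectrum or, if \eqref{eq:gap} holds with $n=1$, the lower edge $E_-$ of the first gap. Then
\[
\N_*(\eps)\leq\exp\big(-c\,\eps^{-d/2}\big)
\]
for small $\eps$. The exponent is exactly $d/2$ if the $\delta$-neighbourhood of each extremal coupling has probability at least $\delta^\kappa$, for some $\kappa$ and all small $\delta$.
\end{thm}

\pf Let $e(t)$ be $\lambda_1^N(v_0+tu)$ in the first case and $\lambda_1^D(v_0+tu)$ in the second. This eigenvalue is simple, so (A2)(a) holds and $e$ is analytic.

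Second-order perturbation theory gives $e''(t)\leq0$. Equality would force $u\phi$ to be proportional to the positive ground state $\phi$, so that $u$ would be constant. Hence $e''<0$, and $e-E_*$ has at most two zeros, each of order at most two.

On $T$ we have $w=|e-E_*|$. Any zero outside $T$ lies at positive distance from $T$. This gives (A1). Since $T$ has at least three points, $\A\neq\A_*$, and the edge is frustrated. Now apply Theorem \ref{thm:main}(i). \qed

\begin{rem}
At the bottom of the spectrum, the case $e(\min T)\neq e(\max T)$ was treated in \cite{KN1}. The case of equality is the one for which \cite{KN2} obtained the exponent $1/2$.
\end{rem}

\begin{rem}
For $d\geq2$, Theorem \ref{thm:main} also applies to any finite alloy of symmetric cells that agree near $\partial Y$. It then covers both edges of every common gap of index zero with a common $n$. No simplicity or non-degeneracy of the band edges has to be assumed.
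\end{rem}

\section{Comparison of one and several dimensions}\label{sec:comp}

In one dimension a face is a point, so any two edge modes can be matched after rescaling. The only question is whether the amplitude drifts. For asymmetric cells it can drift, and a domain wall then binds a mode exactly at the edge energy. This is consistent with the result of \cite{BLS2} that the one-dimensional displacement model, with a symmetric Bernoulli law on the two extreme positions, has no Lifshitz tail.

In higher dimensions, the region where the potentials vanish surrounds each atom, and unique continuation through this region prevents drift. This is the content of (A2)(b). Without some such condition, frustration alone does not produce a Lifshitz tail.

\begin{example}
Let $f$ be smooth and positive on $[-\frac12,\frac12]$, with $f'(\pm\frac12)=0$ and $f(\frac12)=\rho f(-\frac12)$ for some $\rho>1$. Put $v=f''/f$. For $d\geq2$, let $\mathsf P$ be uniform on the $2^d$ cell potentials
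\[
\sum_{j=1}^d v(\sigma_jx_j),\qquad\sigma\in\{\pm1\}^d.
\]
Their Neumann ground states are $\prod_jf(\sigma_jx_j)$, all with eigenvalue $0$. So $E_+=0$ for $n=0$, and (A1) holds.

The edge is frustrated. Indeed, two cells that are adjacent in direction $1$ and have different $\sigma_2$ have non-proportional traces on their common face. A matched field must vanish on both cells, and therefore everywhere.

Define $F(x)=\rho^{-i}f(i-x)$ for $|x-i|\leq\frac12$, $i=0,1,\dots$, and extend $F$ evenly about $x=-\frac12$. This is a $C^1$ function that decays exponentially. The product $\prod_jF(x_j)$ is a zero-energy solution for the configuration with $\sigma_j=+1$ where $i_j<0$, and $\sigma_j=-1$ where $i_j\geq0$.

Cut it off in the outermost cells of the cube of side $2L$ centred at $(-\frac12,\dots,-\frac12)$. The resulting Rayleigh quotient is at most $C\rho^{-2L}$. The configuration on this cube has probability $2^{-d(2L)^d}$. Taking $L$ of order $\log(1/\eps)$ in \eqref{eq:ids} gives
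\[
\N(\eps)\geq\exp\big(-C\log^d(1/\eps)\big).
\]
So Theorem \ref{thm:main}(i) fails without (A2).
\end{example}

Several questions are not settled here. We have determined the Lifshitz exponent, but not the constant in front of $\eps^{-d/2}$, and for laws without atoms our upper and lower bounds on $-\log\N_*$ differ by a factor $\log(1/\eps)$ when $p(\delta)\geq\delta^\kappa$. At the edges of a gap of positive index, the modes need not come from single cells, and our reduction does not apply. Finally, Theorem \ref{thm:rdm} gives the optimal exponent for Bernoulli displacements, but localization for that model would also require a Wegner-type estimate, which we do not prove.

\end{document}
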